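\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{rema}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}

\title[Noncompactness for the $\sigma_k$-Yamabe problem]{Noncompactness and volume bounds for the $\sigma_k$-Yamabe problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A fundamental result on the Yamabe problem is the compactness theorem: {\it If a closed manifold of dimension $3\le n\le 24$ is not conformal to the round sphere, then its conformal metrics of scalar curvature one form a compact set.} Schoen \cite{Sc} conjectured compactness and proved it for locally conformally flat manifolds. After the work of many authors, among them Li-Zhang \cite{LZ} and Marques \cite{Ma1}, Khuri-Marques-Schoen \cite{KMS} deduced the theorem from the positive mass theorem (see \cite{BW} for the latter in all dimensions). Brendle \cite{Br} and Brendle-Marques \cite{BM} showed that compactness fails for $n\ge 25$. Gong-Li \cite{GL} showed that in these dimensions even the volumes can be unbounded.

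The fully nonlinear version of the problem goes back to Viaclovsky \cite{Vi}. Let
\[
A_g=\frac1{n-2}\Big(Ric-\frac{R}{2(n-1)}g\Big)
\]
be the Schouten tensor, and let $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}\subset\R^n$. A metric is {\it $k$-admissible} if the eigenvalues of $g^{-1}A_g$ lie in $\Gamma_k$. On a closed connected manifold $(M^n,g_0)$ one looks for $k$-admissible solutions of
\begin{equation}\label{sk}
\sigma_k(g^{-1}A_g)=1,\qquad g=u^{\frac4{n-2}}g_0 .
\end{equation}
Existence and compactness are known for locally conformally flat manifolds \cite{GW2,LL} and for $k\ge n/2$ \cite{CGY,GV,LN1}, with the usual exception of the sphere. Existence is also known for $k=2$ \cite{GeW,STW}. For $k\ge3$ the equation is variational only in the locally conformally flat case \cite{BG}.

For $k<n/2$ the counterpart of the ADM mass is the Gauss-Bonnet-Chern mass of Ge-Wang-Wu \cite{GWW}; see also Li-Nguyen \cite{LN3}. It takes the value $m^k$ on the metric
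\begin{equation}\label{Sch}
\big(1-2m\,r^{2-\frac nk}\big)^{-1}dr^2+r^2g_{\mathbb S^{n-1}} .
\end{equation}
It was suggested in \cite[Section 8]{GWW} that this mass should enter the $\sigma_2$-Yamabe problem through the Green function, as the ADM mass enters the Yamabe problem. Green functions have since been studied in \cite{LN4,DL}. The a priori estimate one hopes to obtain in this way is the subject of \cite[Problem 1.2]{LN1}:

\

{\it For which $n$ and $k$ are the solutions of \eqref{sk} bounded, unless $(M,g_0)$ is conformal to the round sphere?}

\

For $k=2$, Deng-Lu-Wei \cite{DLW} recently constructed unbounded families on spheres of high dimension, using a reduced energy. We know of no such example for $k\ge3$, where no energy is available. Our first result gives examples for every $k$ and on every admissible manifold. The codimension $n-2k$ can be as small as $8$, although compactness holds when $n-2k\le0$.

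\begin{theo}[Noncompactness]\label{thm1}
Let $k\ge1$ and $n\ge\max\{68,2k+8\}$, and let $(M^n,g_0)$ be closed and $k$-admissible. There is a smooth $k$-admissible metric $\tilde g$, not locally conformally flat, which is arbitrarily $C^1$-close to $g_0$ and equals $g_0$ outside an arbitrarily small ball, with the following property. There are $k$-admissible metrics $g_j=u_j^{4/(n-2)}\tilde g$ with
\[
\sigma_k(g_j^{-1}A_{g_j})=1\qquad\text{and}\qquad \max_M u_j\to\infty .
\]
If $n\ge 2k+9$, one can arrange in addition that $\Vol(M,g_j)\to\infty$.
\end{theo}

The bound $2k+9$ in the last statement is optimal. Below it, the Harnack inequality, known from \cite{LL} for locally conformally flat metrics, holds on every closed manifold.

\begin{theo}[Harnack Inequality]\label{thm2}
Let $2\le k<n/2$ and $n\le 2k+8$. For every closed $(M^n,g_0)$ there is a constant $C$ such that all $k$-admissible solutions of \eqref{sk} satisfy
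\[
\max_M u\cdot\min_M u\le C\qquad\text{and}\qquad \Vol(M,g)\le C .
\]
\end{theo}

\begin{coro}
Let $n\ge68$ and $1\le k<n/2$. The volumes of the $k$-admissible solutions of \eqref{sk} are bounded on every closed $(M^n,g_0)$ if and only if $n\le 2k+8$. For $n=2k+8$ the volumes are always bounded, but compactness fails.
\end{coro}

Theorem \ref{thm1} is a special case of a statement about all the equations considered in \cite{LL,LN1}. Let $\Gamma$ be an open convex symmetric cone with $\Gamma_n\subset\Gamma\subset\Gamma_1$. Let $f\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)$ be symmetric, concave and homogeneous of degree one, with $f>0$ and $\partial_if>0$ in $\Gamma$, and $f=0$ on $\partial\Gamma$. Call $g$ {\it admissible} if the eigenvalues of $g^{-1}A_g$ lie in $\Gamma$. As in \cite{LN1}, define $\mu_\Gamma$ by $(-\mu_\Gamma,1,\dots,1)\in\partial\Gamma$.

\begin{theo}\label{thm3}
Let $n\ge68$ and $\mu_\Gamma\ge\frac{n+8}{n-8}$. Then the first assertion of Theorem \ref{thm1} holds for admissible metrics and the equation $f(g^{-1}A_g)=1$. If $\mu_\Gamma>\frac{n+8}{n-8}$, the second assertion holds as well.
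\end{theo}

Since $\mu_{\Gamma_k}=(n-k)/k$, the two hypotheses read $n\ge2k+8$ and $n\ge 2k+9$ for $f=\sigma_k^{1/k}$. By \cite[Theorem 1.1]{LN1}, the Ricci curvatures of our solutions have no uniform lower bound.

The number $8$ arises as follows. A bubble of scale $\lambda$ is joined to the rest of the manifold by a neck modelled on \eqref{Sch}, whose mass is of order $\lambda^{n-2k}$. The terms of degree $d$ in the background metric act on the bubble with strength $\lambda^{2d}$. For $d\le3$ they act in the same direction as the mass. For $d=4$ they can act against it.

Our quartic model is a variant of Brendle's \cite{Br}. For Yamabe blow-up at points where the Weyl tensor vanishes to finite order, see \cite{Ma2,GLM}. The method differs from these works, because there is no functional and the equation degenerates outside the bubbles. We control the degenerate region by barriers and the maximum principle. We then adjust the background metric, instead of the positions of the bubbles, by one fixed point argument for all the solutions at once.

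\

The paper is organized as follows. Section 2 collects the tools. In Section 3 we compute the force exerted on a bubble by a polynomial perturbation of the metric. In Section 4 we solve a modified equation with prescribed bubbles, and in Section 5 we prove Theorem \ref{thm3}. Theorem \ref{thm2} is proved in Section 6. Section 7 lists some problems.

\section{Preliminaries}

We normalize $f(1,\dots,1)=n$, so that $f\le\sigma_1$. After scaling the metric, the equation becomes
\begin{equation}\label{eq}
f(g^{-1}A_g)=\frac n2 ,
\end{equation}
and the unit sphere is a solution. We write
\[
J=\tr_gA_g,\quad B=A_g-\frac Jng,\quad E=J-\frac n2,\quad \cA=A_g-\frac12g,\quad T=Jg-A_g .
\]
By symmetry, homogeneity and concavity there is $\kappa\ge0$ such that, for small $\cA$,
\begin{equation}\label{exp}
J-f(g^{-1}A_g)=\frac{\kappa}{n-1}|B|^2+O(|\cA|^3).
\end{equation}
For $f=n\big(\sigma_k/\binom nk\big)^{1/k}$ one has $\kappa=k-1$.

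Given a metric $\gamma$, the Schouten tensor of $e^{2w}\gamma$ is
\[
A_w=A_\gamma-\nabla^2w+dw\otimes dw-\tfrac12|dw|^2\gamma .
\]
We write $S\succeq S'$ if the eigenvalues of $\gamma^{-1}(S-S')$ lie in $\overline\Gamma$. Such inequalities can be added, and $f$ is monotone with respect to them. The variable $U$ in the next lemma is the one used in \cite{LN2}.

\begin{lemm}\label{convex}
Let $\tau>0$ with $1+\tau\le\mu_\Gamma$, and put $\alpha=\tau/2$.
\begin{itemize}
\item[(i)] The functions $w$ with $e^{2w}\gamma$ admissible form a convex set, on which $w\mapsto f(\gamma^{-1}A_w)$ is concave.
\item[(ii)] For $U=e^{\alpha w}$ put $\cS[U]=\alpha UA_w$. Then $\cS[cU]=c\,\cS[U]$ and $\cS[U+V]\succeq\cS[U]+\cS[V]$ for all positive $c,U,V$.
\end{itemize}
\end{lemm}

\begin{proof}
With $\xi=d(w_1-w_2)$ we have
\[
A_{(1-t)w_1+tw_2}-(1-t)A_{w_1}-tA_{w_2}=t(1-t)\big(\tfrac12|\xi|^2\gamma-\xi\otimes\xi\big)\succeq0 ,
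\]
which gives (i). With $\xi=d\log(U/V)$ we have
\[
\cS[U+V]-\cS[U]-\cS[V]=\frac{UV}{\tau(U+V)}\big(|\xi|^2\gamma-(2+\tau)\,\xi\otimes\xi\big)\succeq0 ,
\]
which gives (ii).
\end{proof}

We use the following three known results.

\smallskip
\noindent{\bf (E) Local estimates} \cite{GW1,Ch}. Let $w\in C^4(B_1)$ be an admissible solution of $f(\gamma^{-1}A_w)=\Psi(x,w)>0$. Then $|\nabla w|+|\nabla^2w|\le C$ on $B_{1/2}$. The constant depends on $f$, on the $C^4$ geometry of $\gamma$, and on an upper bound for $\Psi$ and its first two derivatives at the points $(x,w(x))$. If $w$ is also bounded, higher estimates follow from the Evans-Krylov and Schauder theorems.

\smallskip
\noindent{\bf (L) Liouville theorem} \cite[Theorem 1.3]{LL}. An admissible solution $e^{2w}\delta$ of \eqref{eq} on $\R^n$ is a round metric, that is, $e^w=2a/(a^2+|z-z_0|^2)$.

\smallskip
\noindent{\bf (S) Small solutions} \cite[Theorem 1.1]{Sa}. Let $F(D^2v,Dv,v,x)$ be degenerate elliptic, and uniformly elliptic and $C^2$ near $\{(0,0,0)\}\times B_1$. Assume $F(0,0,0,\cdot)=0$. Then solutions which are sufficiently small in $L^\infty(B_1)$ are as small as we wish in $C^{2,1/2}(B_{1/2})$. The same holds for smooth $F$ if $F(0,0,0,\cdot)$ is merely small in $C^3$. Indeed, on small balls one can subtract a small classical solution given by the implicit function theorem.

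\smallskip
On $\R^n$ we put
\[
\rho=1+|z|^2,\qquad w_0=\log(2/\rho),\qquad g_S=e^{2w_0}\delta .
\]
The Laplacian of the round metric $g_S$ satisfies
\begin{equation}\label{lap}
\Delta_S\,\rho^p=\rho^p\Big(p(n-1-p)-\frac p2(n-2-2p)\rho\Big).
\end{equation}
Let $X_0=z^i\partial_i$ and $X_a=\partial_a$ for $1\le a\le n$. The functions $Z_a=-\frac1n\dv_{g_S}X_a$ are $Z_0=1-2/\rho$ and $Z_a=2z_a/\rho$. They span the kernel $\cZ$ of $\Delta_S+n$.

Let $g=e^{2(w_0+\varphi)}\gamma$ with $\det\gamma=1$, and let $X=X_a$ with $0\le a\le n$. Then $\frac12\mathcal L_Xg=-Zg+S$, where
\[
Z=Z_a-X\varphi,\qquad S=\tfrac12e^{2(w_0+\varphi)}(X\gamma_{ij})\,dz^idz^j ,
\]
and $S$ is trace-free. The tensor $T$ is a multiple of the Einstein tensor, so it is divergence-free. Hence on $\Omega_t=\{|z|\le t\}$ we have the Pohozaev identity in Schoen's form,
\begin{equation}\label{poh}
\int_{\partial\Omega_t}\Big(T-\frac{n-1}2g\Big)(X,\nu)\,d\sigma_g+\int_{\Omega_t}\big[(n-1)EZ+\langle B,S\rangle\big]\,dv_g=0 .
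\end{equation}

\section{The force on a bubble}

Let $H$ be a symmetric matrix of polynomials with
\begin{equation}\label{gauge}
\tr H=0,\qquad H_{ij}z^j=0,\qquad \partial_i\partial_jH_{ij}=0 .
\end{equation}
For the metric $e^{2w_0}\exp(\omega H)$ we have $\cA=\omega\,b+O(\omega^2)$, where
\begin{equation}\label{b}
b=b(H)=P+\rho^{-1}X_0H,\qquad P_{ij}=\frac{\partial_i\partial_lH_{lj}+\partial_j\partial_lH_{li}-\Delta H_{ij}}{2(n-2)} .
\end{equation}
Here $P$ is the linearized Schouten tensor of $\exp(\omega H)$. The second term comes from the Hessian of the radial function $w_0$. Note that $b$ is trace-free.

In view of \eqref{exp} and \eqref{poh} we define, for $2\deg H+4<n$,
\begin{gather*}
Q_a(H)=Q_a'(H)+\kappa\,Q_a''(H),\\
Q_a'=2^{n-3}\int_{\R^n}\rho^{2-n}\,b\cdot X_aH\,dz,\qquad Q_a''=2^{n-4}\int_{\R^n}\rho^{4-n}Z_a|b|^2\,dz .
\end{gather*}
Products and norms in this section are Euclidean.

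We first consider the terms of degree two and three in conformal normal coordinates \cite{LP},
\begin{equation}\label{jets}
H^{(2)}_{ij}=-\tfrac13R_{ikjl}z^kz^l,\qquad H^{(3)}_{ij}=-\tfrac16R_{ikjl,m}z^kz^lz^m .
\end{equation}
Here $R_{ij}=0$ and $R_{ij,m}+R_{jm,i}+R_{mi,j}=0$. These polynomials satisfy \eqref{gauge}. For $\kappa=0$ the next lemma is the sign used in \cite{LZ,Ma1}.

\begin{lemm}\label{low}
The form $Q_0$ is positive definite on the polynomials $H^{(2)}$ if $n>8$, and on the sums $H^{(2)}+H^{(3)}$ if $n>10$.
\end{lemm}

\begin{proof}
The two degrees are orthogonal by parity. For $H=H^{(2)}$ we have $b=2H/\rho$. Thus $Q_0'>0$, and $Q_0''>0$ because $\int\rho^{2-n}Z_0|H|^2=\frac6{n-2}\int\rho^{2-n}|H|^2$.

For $H=H^{(3)}$ we have $P_{ij}=\frac1{n-2}R_{ij,m}z^m$. Let a bar denote the mean over the unit sphere, and put $p=\overline{|P|^2}$ and $q=\overline{|3H|^2}$. The identities $R_{ikjl,l}=R_{ij,k}-R_{kj,i}$ and $R_{ij,k}R_{kj,i}=-\frac12|\nabla Ric|^2$ give
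\[
\overline{P\cdot 3H}=-\vartheta p\quad\text{with}\quad\vartheta=\frac{2(n-2)}{n+2},\qquad\qquad \overline{|P^\top|^2}=\frac{n+1}{n+2}\,p ,
\]
where $P^\top$ is the part of $P$ tangent to the sphere. Since $H$ is tangential, the Cauchy-Schwarz inequality yields $p\le\frac{(n+1)(n+2)}{4(n-2)^2}q$.

Use $\xi=|z|^2/\rho$ as the radial variable. Up to positive factors, $Q_0'$ is the mean of $q\xi-\vartheta p$ for the Beta distribution with parameters $(\frac n2+2,\frac n2-4)$. Similarly $Q_0''$ is the mean of $(2\xi-1)(p-2\vartheta p\xi+q\xi^2)$ for the parameters $(\frac n2+1,\frac n2-5)$. So $Q_0'$ and $Q_0''$ are positive multiples of
\begin{align*}
\frac{n+4}{2(n-2)}q-\frac{2(n-2)}{n+2}p&\ \ge\ \frac{3q}{2(n-2)},\\
\frac{2(n+2)(n+4)}{(n-2)(n-3)}q-\frac{8n-10}{n-3}p&\ \ge\ \frac{9(n+2)q}{2(n-2)^2},
\end{align*}
respectively.
\end{proof}

We now turn to degree four. Write $z=(z_1,z')$. Choose two nonzero algebraic Weyl tensors, one on the coordinates $z_2,\dots,z_5$ and one on $z_6,\dots,z_9$. Let $H_0$ and $H_1$ be the corresponding matrices $W_{ikjl}z^kz^l$. They are harmonic, divergence-free and independent of $z_1$, and they satisfy \eqref{gauge}. For $s\in\R$ and $t\in\R^n$ put
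\[
H_{s,t}=(s-|z'|^2)H_0+\eta\,(1+t\cdot z)H_1 .
\]
This matrix also satisfies \eqref{gauge}. Its quartic part is independent of $s$, $t$ and $z_1$.

\begin{lemm}\label{quartic}
Let $n\ge68$. There are $0<s_1<s_2$ and $\eta>0$ such that, for $s_1\le s\le s_2$ and $|t|\le1$,
\[
Q_0(H_{s_1,t})<0<Q_0(H_{s_2,t}),\qquad\qquad \sum_{a=1}^nt_aQ_a(H_{s,t})>0\quad\text{if }|t|=1 .
\]
\end{lemm}

\begin{proof}
The tensors $b$ and $X_aH$ arising from the two summands of $H_{s,t}$ have their indices in different blocks. So there are no cross terms.

\medskip
\noindent{\bf Step 1.} For $H=(1-\theta|z'|^2)H_0$ we have $\Delta H=-2(n+3)\theta H_0$. Hence
\[
X_0H=(2-4\theta|z'|^2)H_0,\qquad b=\Big(\frac{2-4\theta|z'|^2}\rho+\frac{n+3}{n-2}\,\theta\Big)H_0 .
\]
All the integrals are of the form
\[
\int_{\R^n}\rho^{-p}|z'|^{2q}|H_0|^2dz=c\,\frac{\Gamma(q+\frac{n+3}2)\,\Gamma(p-q-\frac{n+4}2)}{\Gamma(p)} ,
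\]
where $\Gamma$ is Euler's function and $c>0$. Inserting $Z_0$ multiplies this integral by $(n+4+2q-p)/p$. We find that $Q_0'$ and $Q_0''$ are positive multiples of
\begin{align*}
&1-\frac{3(n+3)}{n-8}\,\theta+\frac{2(n+3)(n+7)}{(n-8)(n-10)}\,\theta^2,\\
&3-\frac{9(n+3)}{n-10}\,\theta+\frac{2(n+3)(3n^2+21n-64)}{(n-2)(n-10)(n-12)}\,\theta^2 ,
\end{align*}
respectively. Both are positive for small $\theta$. At $\theta_*=\frac{2(n-8)}{3(n+3)}$ their values are
\[
-\frac{n^2-55n+178}{9(n+3)(n-10)}\qquad\text{and}\qquad-\frac{3n^4-243n^3+2960n^2-14084n+21104}{9(n+3)(n-2)(n-10)(n-12)} .
\]
For $n\ge68$ both are negative, because $3n^2-243n+2960\ge308$ and $308n>14084$. Take $s_1=1/\theta_*$, then $s_2$ large, and then $\eta$ small. This proves the first assertion.

\medskip
\noindent{\bf Step 2.} Let $a\ge1$. By parity, the only contribution to $Q_a$ is the cross term between $\eta H_1$ and $\eta(t\cdot z)H_1$. The cyclic sum of $\partial_l(H_1)_{ij}$ vanishes. Writing $\partial_t=t^a\partial_a$, we obtain from \eqref{b}
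\[
b(H_1)=\frac2\rho H_1,\qquad b\big((t\cdot z)H_1\big)=-\frac{3}{2(n-2)}\partial_tH_1+\frac{3\,t\cdot z}\rho H_1 .
\]
We integrate by parts, using that $H_1$ has mean zero on spheres about the origin. This gives $\int\rho^{2-n}\,b((t\cdot z)H_1)\cdot\partial_tH_1=0$, and then
\[
\sum_{a\ge1}t_aQ_a=2^{n-2}\eta^2\!\int\rho^{2-n}|H_1|^2\Big\{\Big(\frac1{2\rho}+\frac{3\kappa}{2(n-2)}\Big)|t|^2+\Big(\frac{n-1}{\rho^2}+\frac{3\kappa}\rho\Big)(t\cdot z)^2\Big\}dz .
\]
This is positive for $t\ne0$.
\end{proof}

\section{Solutions with prescribed bubbles}

In this section and the next, $n\ge68$ and $\mu_\Gamma\ge\frac{n+8}{n-8}$. We put
\[
\tau=\min\{\mu_\Gamma-1,\tfrac13\},\qquad\alpha=\frac\tau2,\qquad\sigma=\frac{n\tau}{2+\tau}.
\]
Then $\sigma\ge8$, with equality exactly when $\mu_\Gamma=\frac{n+8}{n-8}$.

Let $g_1$ be an admissible metric on $M$ which equals $e^{2\phi}\delta$ on a neighborhood of a closed coordinate ball $\overline B_1$. Extend $\phi$ smoothly to $M$. Consider smooth trace-free symmetric matrices $h$ such that
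\begin{equation}\label{class}
\operatorname{supp}h\subset B_{1/2},\qquad\|h\|_{C^2}\le\delta_0,\qquad h=\partial h=0\ \text{ on the $x_1$-axis}.
\end{equation}
Let $g_h$ equal $e^{2\phi}\exp(h)$ on $B_1$ and $g_1$ elsewhere, and put $\gamma=e^{-2\phi}g_h$. We take $\delta_0$ so small that $A_{g_h}\succeq c\,\gamma$ for a fixed $c>0$.

Fix $\epsilon>0$, $\ell>0$ and distinct points $a_1,\dots,a_N\in B_{1/2}$ on the axis. For small $\lambda>0$ put $\omega=\epsilon\lambda^4$, and assume that
\begin{equation}\label{model}
h(a_i+\lambda z)=\omega H_{s_i,t_i}(z)\quad\text{for }\lambda|z|\le\ell,\qquad s_i\in[s_1,s_2],\quad|t_i|\le1 .
\end{equation}
Here and below, $(s_i,t_i)$ denotes the pair of parameters attached to $a_i$, while $[s_1,s_2]$ always denotes the interval of Lemma \ref{quartic}.

\medskip
\noindent{\it Convention.} Constants $c$ and $C$ may depend on $f$, $g_1$, $N$ and the mutual distances of the $a_i$. They do not depend on $\epsilon$, $\ell$, $\lambda$ or $h$. In particular, for $N=1$ they do not depend on $a_1$. The symbol $o(\cdot)$ and the words ``$\lambda$ small'' refer to $\lambda\to0$ with $\epsilon$, $\ell$ and the $a_i$ fixed. They are uniform in $h$ and in the functions $\psi_i$ below.

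\medskip
Put $R_i=(\lambda^2+|x-a_i|^2)^{1/2}$ and $w_i=\log(2\lambda/R_i^2)$. For a function $w$ on $M$ put $\varphi_i=w-w_i$. Near $a_i$ we use the coordinate $z=(x-a_i)/\lambda$, so that $R_i^2=\lambda^2\rho$.

Let $\chi(z)$ be a radial cutoff function equal to $1$ for $|z|\le r_0$ and supported in the interior of $D=\{|z|\le2r_0\}$. The constant $r_0$ will be chosen large, and $\chi_i$ denotes the copy of $\chi$ at $a_i$. Given functions $\psi_i$ on $D$ with $\|\psi_i\|_{C^{3,1}}\le\omega$, we study the equation
\begin{equation}\label{mod}
\cN(w):=f(\gamma^{-1}A_w)-\frac n2e^{2w}K=0,\qquad K=\exp\Big(-n\sum_i\chi_i(\varphi_i-\psi_i)\Big).
\end{equation}
The factor $K$ restores the maximum principle on the bubbles. By Lemma \ref{convex}, $\cN$ is concave.

\begin{lemm}\label{barrier}
For large $r_0$ and small $\lambda$ the following hold.
\begin{itemize}
\item[(i)] There is an admissible function $\overline w$ on $M$, independent of $h$ and the $\psi_i$, such that $\cN(\overline w)>0$ and $cR_i^\tau\le\overline w-w_i\le CR_i^\tau$ for $R_i\le c$.
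\item[(ii)] For a large constant $C_0$, the function $\underline w_i=w_i+\log(1-C_0R_i^\tau)$ satisfies $\tr_\gamma A_w<\frac n2e^{2w}K$ on $\{C_0R_i^\tau<1\}$.
\end{itemize}
\end{lemm}

\begin{proof}
Write $R=R_i$. By \eqref{class}, $|h|+R|\partial h|+R^2|\partial^2h|\le CR^2$. So if $R|\partial w|+R^2|\partial^2w|\le C$, replacing $\gamma$ by $\delta$ changes $\gamma^{-1}A_w$ by a bounded amount.

\medskip
\noindent{\bf Step 1.} On $B_1$ consider
\[
V=\Big(\frac{2\lambda}{R^2}\Big)^\alpha,\qquad V'=\lambda^\alpha\Big(\frac\lambda R\Big)^\alpha,\qquad V''=\lambda^\alpha\big(4-R^{3/2}\big).
\]
The metric $V^{2/\alpha}\delta$ is round. The Schouten eigenvalues of $R^{-2}\delta$ are convex combinations of $(1,\dots,1)$ and $\frac12(-1,1,\dots,1)$, and both vectors lie in $\Gamma$. Also $\partial^2R^{3/2}\ge\frac34R^{-1/2}\delta$. Hence
\begin{gather*}
\cS[V]\succeq\Big(\frac\alpha2V^{1+2/\alpha}-C\lambda^\alpha R^{-\tau}\Big)\gamma,\\
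\cS[V']\succeq\big(cV'R^{-2}-C\lambda^\alpha\big)\gamma,\qquad \cS[V'']\succeq\lambda^\alpha\big(cR^{-1/2}-C\big)\gamma .
\end{gather*}
Since $\tau<\frac12$, the term $R^{-\tau}$ is absorbed by $R^{-1/2}$ and a constant.

Let $\zeta$ be a cutoff function equal to $1$ on $B_{3/4}$ and supported in $B_1$. Define
\[
e^{\alpha\overline w}=U=\sum_i\zeta^2\,(V_i+V_i'+V_i'')+C_1\lambda^\alpha e^{\alpha\phi}.
\]
Where $0<\zeta<1$, the tensors $\cS[\zeta^2(V_i+V_i'+V_i'')]$ are $O(\lambda^\alpha)$. Moreover $\cS[e^{\alpha\phi}]\succeq c\gamma$. For large $C_1$, Lemma \ref{convex} therefore gives $\cS[U]\succeq\Phi\gamma$ with
\[
\Phi=\lambda^\alpha+\mathbf 1_{B_{3/4}}\sum_i\Big(\frac\alpha2V_i^{1+2/\alpha}+cV_i'R_i^{-2}\Big).
\]
Thus $\overline w$ is admissible, and $\cN(\overline w)>0$ wherever $\Phi>\frac\alpha2U^{1+2/\alpha}K$.

Away from the points $a_i$ this inequality holds, because $U\le C\lambda^\alpha$ and $K=1$. For $R\le c$ we have $\lambda^\alpha\le U-V\le C\lambda^\alpha$. This gives the stated bounds for $\overline\varphi=\overline w-w_i$. In particular $|\psi_i|\le\overline\varphi/2$, and so $K\le1$. It also gives
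\[
U^{1+2/\alpha}\le V^{1+2/\alpha}+C\lambda^\alpha\rho^{-1}R^{-2}.
\]
Since $V'=\lambda^\alpha\rho^{-\alpha/2}$, the inequality holds for $|z|\ge r_0$ if $r_0$ is large. For $|z|\le r_0$ it holds because $(U/V)^{1+2/\alpha}K\le\exp\big((2+\alpha-\frac n2)\overline\varphi\big)<1$. This proves (i).

\medskip
\noindent{\bf Step 2.} Let $G=C_0R^\tau$, $y=G/(1-G)$ and $\varphi=\log(1-G)$. Then $G\le-\varphi\le y$ and $K\ge1$. We compute in the metric $e^{2w_i}\gamma$, whose function $J$ equals $\frac n2+O(\rho R^2)$. Since $\Delta\varphi+|d\varphi|^2=-\Delta G/(1-G)$, formula \eqref{lap} gives, for large $C_0$,
\[
e^{-2w_i}\tr_\gamma A_{\underline w_i}=J-\Delta\varphi-\frac{n-2}2|d\varphi|^2\le\frac n2+(n-c\rho)\,y .
\]
For $|z|\ge r_0$ this is less than $\frac n2-ny\le\frac n2e^{2\varphi}K$, if $r_0$ is large. For $|z|\le r_0$ we have $y=(1+o(1))G$ and $\omega=o(G)$. There $\frac n2e^{2\varphi}K\ge\frac n2\big(1+(n-2)G-n\omega\big)$, which is again larger.
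\end{proof}

\begin{prop}\label{solve}
For small $\lambda$, equation \eqref{mod} has exactly one admissible solution $w<\overline w$. It depends continuously, in $C^4$, on $h\in C^\infty$ and $\psi_i\in C^3$. It satisfies
\begin{equation}\label{crude}
|\varphi_i|\le CR_i^\tau\qquad\text{for }R_i\le c .
\end{equation}
\end{prop}

\begin{proof}
For $0\le t\le1$ consider the concave operators
\[
\cN_t(w)=\cN(w)-t\,\cN(\overline w)\,e^{\Lambda(\overline w-w)} .
\]
The function $\overline w$ solves $\cN_1=0$. For large $\Lambda$ the linearization there has a positive zeroth order coefficient. So the solution continues to solutions $w_t$ for $t$ near $1$, and $w_t<\overline w$ for $t<1$ by the maximum principle.

For $t<1$ we have $\cN_t(\overline w)>0$, so $w_t$ cannot touch $\overline w$ as $t$ decreases. We also have $\tr_\gamma A_{w_t}\ge f(\gamma^{-1}A_{w_t})\ge\frac n2e^{2w_t}K$. By Lemma \ref{barrier}(ii), $w_t$ cannot touch $\underline w_i$, which tends to $-\infty$ at the boundary of its domain. Hence $\underline w_i<w_t<\overline w$.

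Concavity gives $\cN_t'(w_t)(\overline w-w_t)\ge\cN_t(\overline w)>0$. The linearization thus has a positive strict supersolution and is invertible. This is the openness in $t$.

The function $e^{(n-2)w_t/2}$ is a supersolution of the conformal Laplacian of $\gamma$, which is a positive operator. The lower bound near $a_1$ therefore gives a lower bound on $M$. Closedness now follows from (E). We reach $t=0$, and \eqref{crude} holds.

Let $w,w'<\overline w$ be two solutions. By concavity $\cN\big((1-t)w+t\overline w\big)>0$ for $0<t\le1$, so these functions cannot touch $w'$ from above. Hence $w\ge w'$, and $w=w'$ by symmetry. Continuity follows from uniqueness and the implicit function theorem.
\end{proof}

The linearization of \eqref{mod} on a round bubble is
\[
\mathcal L=-\Delta_S-n+\frac{n^2}2\chi .
\]
If $r_0$ is large, $\mathcal L$ is positive on $\mathbb S^n$, and by \eqref{lap}
\begin{equation}\label{super}
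\mathcal L\rho^p\ge c\,\rho^{p+1}\qquad\text{for }p=2\text{ and }p=n/4 .
\end{equation}
Put $\cK\psi=\frac{n^2}2\mathcal L^{-1}(\chi\psi)$. This operator is compact on $C^3(D)$ and on $C^4(D)$. It is symmetric for the pairing $\int\chi\,\psi\psi'\,dv_S$, and the kernel of $I-\cK$ is $\cZ$. Let $\cZ^\perp$ be the complement of $\cZ$ for this pairing, and let $\Pi$ be the projection onto $\cZ^\perp$. Then $I-\cK$ is invertible on $\cZ^\perp$.

\begin{lemm}\label{fine}
Let $g=e^{2w}\gamma$ be given by Proposition \ref{solve}. Let $L=(\delta_1\lambda^{-\tau})^{1/(2+\tau)}$, where $\delta_1$ is a small constant, so that $L^{-n}=C\lambda^\sigma$. For $|z|\le L$ the tensor $\cA$ is small, $|X_a\varphi_i|\le C$, and
\begin{equation}\label{Aest}
|\cA|_g\le C\big(\omega\rho^3+L^{-2-n/2}\rho^{1+n/4}\big).
\end{equation}
Moreover $\varphi_i-\cK\psi_i=o(\omega)$ in $C^4_{loc}(\R^n)$.
\end{lemm}

\begin{proof}
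We omit the index $i$. Since $\lambda L\to0$, \eqref{model} holds for $|z|\le4L$. Let $g_*=e^{2w_0}\exp(\omega H_{s,t})$. Its tensor $\cA_*$ is $O(\omega\rho^3)$, with the corresponding derivative bounds. Note that $\omega L^6\to0$, because $\tau\le\frac13$. With respect to $g_*$ the equation reads
\[
f\Big(\tfrac12I+\cA_*-\nabla^2\varphi+d\varphi\otimes d\varphi-\tfrac12|d\varphi|^2I\Big)=\frac n2e^{2\varphi}K .
\]

By \eqref{crude}, $|\varphi|\le C\delta_1\rho^{-1}$ for $|z|\le4L$. Near a point where $\rho=\rho_0$, the metric $\rho_0g_*$ has bounded geometry on a ball of fixed radius. There the function $\rho_0\varphi$ is $O(\delta_1)$. It solves an equation to which (S) applies, if we extend $f$ by zero outside $\Gamma$. So for small $\delta_1$ it is small in $C^{2,1/2}$ on these balls, for $|z|\le2L$.

It follows that $\varphi$ solves a linear equation $\mathcal L'\varphi=O(\omega\rho^3)$ on $\Omega_{2L}$. On the rescaled balls, the coefficients of $\mathcal L'$ are close in $C^{1/2}$ to those of $\mathcal L$. Hence \eqref{super} holds for $\mathcal L'$ too. Since $|\varphi|\le CL^{-2}$ on $\partial\Omega_{2L}$, the maximum principle gives
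\[
|\varphi|\le C\big(\omega\rho^2+L^{-2-n/2}\rho^{n/4}\big).
\]
Schauder estimates on the rescaled balls now give \eqref{Aest}.

Finally, $\sigma\ge8$ implies $L^{-2-n/2}=o(\omega)$. Along any sequence $\lambda\to0$ we may assume that $\psi/\omega\to\hat\psi$ in $C^3$ and $\varphi/\omega\to\hat\varphi$ in $C^4_{loc}$. Since $b$ is trace-free, $\mathcal L\hat\varphi=\frac{n^2}2\chi\hat\psi$ on $\R^n$. The bound $|\hat\varphi|\le C\rho^2$ makes the singularity at infinity removable, because $4<n-2$. Hence $\hat\varphi=\cK\hat\psi$.
\end{proof}

We measure the failure of the equation $K=1$ by the numbers
\[
c_{i,a}=\frac{n^2(n-1)}2\int\chi\,(\varphi_i-\psi_i)\,Z_a\,dv_S,\qquad0\le a\le n .
\]

\begin{lemm}\label{force}
If $\psi_i=\Pi\varphi_i$, then
\[
\big|c_{i,a}-\omega^2Q_a(H_{s_i,t_i})\big|\le o(\omega^2)+C\lambda^\sigma .
\]
\end{lemm}

\begin{proof}
We omit the index $i$. We have $\psi=(I-\cK)^{-1}\Pi(\varphi-\cK\psi)=o(\omega)$. So $\varphi=o(\omega)$ in $C^4_{loc}$, and $B=\omega\,b(H_{s,t})+o(\omega)$ on compact sets. On $D$ the function $\varphi-\psi$ belongs to $\cZ$, so its size is comparable to that of the vector $\mathbf c=(c_0,\dots,c_n)$.

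Apply \eqref{poh} on $\Omega_L$ with $X=X_a$, and write
\[
E=\big(J-f(g^{-1}A_g)\big)+\frac n2(K-1).
\]
The boundary term is $O(L^{-n})$, since $\cA$ is bounded and $|X|_g\le C/L$ on $\partial\Omega_L$. The term with $K-1$ contributes $-c_a+o(|\mathbf c|)$.

By \eqref{exp} and \eqref{Aest}, and since $|S|_g\le C\omega\rho^2$, the remaining integrand is bounded by
\[
C\big(\omega^2\rho^6+L^{-4-n}\rho^{2+n/2}\big).
\]
Its integral over $\{r\le|z|\le L\}$ is therefore at most $C(\omega^2r^{12-n}+L^{-n})$. After division by $\omega^2$, its integral over a fixed ball $\Omega_r$ converges to the part of $Q_a$ over $\Omega_r$. Letting $r\to\infty$ we obtain
\[
c_a+o(|\mathbf c|)=\omega^2Q_a+o(\omega^2)+O(L^{-n}).
\]
Since $L^{-n}=C\lambda^\sigma$ and $\sigma\ge8$, the lemma follows.
\end{proof}

\section{Noncompactness}

\noindent{\it Proof of Theorem \ref{thm3}.}

\medskip
\noindent{\bf Step 1. A conformally flat ball.} In conformal normal coordinates at a point, $g_0=e^{2\phi}(\delta+q)$ with $q=H^{(2)}+O(|x|^3)$ as in \eqref{jets}. For small $r$, choose a cutoff function $\xi$ which vanishes for $|x|\le r^2$, equals $1$ for $|x|\ge r$, and satisfies $|x||\partial\xi|+|x|^2|\partial^2\xi|\le C/|\log r|$.

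The linearized Ricci tensor of $H^{(2)}$ is zero. Hence, as $r\to0$, the metric $g_1=e^{2\phi}(\delta+\xi q)$ tends to $g_0$ in $C^1$ and its Schouten tensor tends to that of $g_0$ uniformly. So $g_1$ is admissible for small $r$. After rescaling the coordinates we are in the situation of Section 4.

\medskip
\noindent{\bf Step 2. A family of metrics.} If $\sigma>8$, put $N_j=j$ and $\epsilon=1$. If $\sigma=8$, put $N_j=1$. In that case the constant $C$ in Lemma \ref{force} does not depend on $\epsilon$ or on the point. We then fix $\epsilon$ so large that $C\epsilon^{-2}$ is less than $\frac1{4n}$ times the smallest absolute value of the three quantities in Lemma \ref{quartic}.

Let $\zeta$ be a cutoff function equal to $1$ on $B_1$ and supported in $B_2$. Choose $\ell_0<\frac14$ so small that
\[
h_0=-\epsilon\,\zeta(x/\ell_0)\,|x'|^2H_0(x)
\]
has $C^2$ norm at most $\delta_0/2$. This is possible because that norm is $O(\epsilon\ell_0^2)$.

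Choose points $a_{ji}$ on the axis, for $j\ge1$ and $1\le i\le N_j$, and radii $\ell_j$. We require the balls $B(a_{ji},2\ell_j)$ to be pairwise disjoint and contained in $B_{\ell_0}$. Given parameters $(s_{ji},t_{ji})\in\mathcal P:=[s_1,s_2]\times\{|t|\le1\}$, let $h=h_0+\sum_jh_j$, where
\[
h_j=\epsilon\sum_i\zeta\Big(\frac{x-a_{ji}}{\ell_j}\Big)\Big[s_{ji}\lambda_j^2H_0(x)+\eta\lambda_j\big(\lambda_j+t_{ji}\cdot(x-a_{ji})\big)H_1(x)\Big].
\]
Since $H_0$ and $H_1$ do not depend on $x_1$, \eqref{model} holds at the points $a_{ji}$ with $\lambda=\lambda_j$ and $\ell=\ell_j$.

We choose $\lambda_j<1/j$ so small that the following three conditions hold.
\begin{itemize}
\item[(a)] $\|h_j\|_{C^{j+1}}\le2^{-j-1}\delta_0$ for all values of the parameters.
\item[(b)] Section 4 applies to the points $a_{j1},\dots,a_{jN_j}$, and
\[
\|(I-\cK)^{-1}\Pi(\varphi_i-\cK\psi_i)\|_{C^{3,1}}\le\omega_j:=\epsilon\lambda_j^4 .
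\]
\item[(c)] Whenever $\psi_i=\Pi\varphi_i$, we have $c_{i,0}<0$ if $s_{ji}=s_1$, $c_{i,0}>0$ if $s_{ji}=s_2$, and $\sum_{a\ge1}(t_{ji})_ac_{i,a}>0$ if $|t_{ji}|=1$.
\end{itemize}
Condition (b) can be met by Lemma \ref{fine}, and (c) by Lemmas \ref{quartic} and \ref{force}. These lemmas are uniform in $h$, so the choices for different $j$ are independent. By (a), $h$ is smooth and satisfies \eqref{class}. It depends continuously in $C^\infty$ on the parameters, in the product topology.

\medskip
\noindent{\bf Step 3. The fixed point.} Let $\mathcal B_j=\{\psi\in\cZ^\perp:\|\psi\|_{C^{3,1}}\le\omega_j\}$ with the $C^3$ topology. Here $D$, $\cZ^\perp$ and $\cK$ are those of the $j$-th group of points. The set
\[
\mathcal C=\prod_j\big(\mathcal B_j\times\mathcal P\big)^{N_j}
\]
is compact and convex. A point of $\mathcal C$ determines $h$. For each $j$ it then determines, by Proposition \ref{solve}, a solution of \eqref{mod} with bubbles at the $j$-th group of points. Let $\varphi_{ji}$ and $\mathbf c_{ji}\in\R^{n+1}$ be the associated functions and vectors. Define a map by
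\[
\psi_{ji}\mapsto(I-\cK)^{-1}\Pi(\varphi_{ji}-\cK\psi_{ji}),\qquad(s_{ji},t_{ji})\mapsto\pi\big((s_{ji},t_{ji})-\mathbf c_{ji}\big),
\]
where $\pi$ is the nearest point projection onto $\mathcal P$. This map is continuous, and by (b) it sends $\mathcal C$ to itself. By the Schauder-Tychonoff theorem it has a fixed point.

At the fixed point $\psi_{ji}=\Pi\varphi_{ji}$, and $-\mathbf c_{ji}$ lies in the normal cone of $\mathcal P$ at $(s_{ji},t_{ji})$. By (c) this point is not on $\partial\mathcal P$. So $\mathbf c_{ji}=0$, and hence $\varphi_{ji}=\psi_{ji}$ on $D$. Therefore $K=1$ for every $j$.

Put $\tilde g=g_h$. For each $j$ we have found an admissible solution $g_j$ of \eqref{eq} conformal to $\tilde g$, and it is smooth by elliptic regularity. By \eqref{crude}, the conformal factor $e^w$ at $a_{j1}$ is comparable to $1/\lambda_j$, and $\Vol(M,g_j)\ge\frac13N_j|\mathbb S^n|$, provided $\lambda_j$ is small. Finally, by \eqref{model} the Weyl tensor of $\tilde g$ at $a_{j1}$ is nonzero. This proves Theorem \ref{thm3}, and with it Theorem \ref{thm1}. \qed

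\section{Harnack inequality for $n\le2k+8$}

In this section $f=n\big(\sigma_k/\binom nk\big)^{1/k}$ with $2\le k<n/2$, and
\[
\sigma=n-2k\le8,\qquad\tau=\frac nk-2,\qquad\beta=n-\frac nk=n-2-\tau .
\]
The upper bound for $T$ in the next lemma is the Ricci bound of Guan-Viaclovsky-Wang \cite{GVW}.

\begin{lemm}\label{alg}
A $k$-admissible solution of \eqref{eq} satisfies
\[
|A_g|\le J,\qquad E\ge0,\qquad|B|^2\le nE+2E^2,\qquad0\le\beta\,T\le(n-1)Jg .
\]
\end{lemm}

\begin{proof}
The condition $\sigma_2>0$ gives $|A_g|\le J$, and hence $T\ge0$. Maclaurin's inequality gives $\frac{n^2}4=f^2\le J^2-|B|^2$, which yields the two assertions about $E$.

Let $x_1$ be an eigenvalue of $A_g$, and let $y>0$ be the mean of the others. By convexity $(x_1,y,\dots,y)\in\Gamma_k$, so $x_1>-\frac{n-k}ky$ and $J>\beta y$. The corresponding eigenvalue of $T$ is $(n-1)y$.
\end{proof}

Consider a sequence of solutions $g=u^{4/(n-2)}g_0$ with $\max u\to\infty$. We omit the index and pass to subsequences freely. Take conformal normal coordinates $x$ at a maximum point of $u$, and rescale the conformal normal metric to have determinant one. The resulting metric $\gamma\in[g_0]$ satisfies, with uniform bounds,
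\[
\gamma=\delta+H^{(2)}+H^{(3)}+O(|x|^4).
\]
Its conformal factor with respect to $g_0$ is $1+O(|x|^2)$. By the Gauss lemma, $X_0$ is orthogonal to the coordinate spheres.

Put $z=x/\lambda$ and write $g=e^{2w}\gamma_{ij}(\lambda z)\,dz^idz^j$, where $\lambda\to0$ is chosen so that $w(0)=\log2$. From now on $\gamma$ denotes $\gamma_{ij}(\lambda z)\,dz^idz^j$. Then $w\le C$, and $\varphi=w-w_0$ satisfies $\varphi(0)=0$ and $d\varphi(0)=0$. By (E) and (L), $\varphi\to0$ in $C^\infty_{loc}(\R^n)$.

Fix a small $\eta_0>0$. Let $L$ be the largest number such that $\Omega_{4L}$ lies in the chart and $|\varphi|\le\eta_0$ on $\Omega_{4L}$. Then $L\to\infty$.

\begin{prop}\label{neck}
$\liminf\lambda L>0$.
\end{prop}

\begin{proof}
Suppose that $\lambda L\to0$. Then $|\varphi|=\eta_0$ at some point of $\partial\Omega_{4L}$.

\medskip
\noindent{\bf Step 1. Decay along the neck.} Let $p=\frac14\min\{\tau,1\}$ and $\Theta=\max_{\Omega_{4L}}|\varphi|\rho^{-p}$. We claim that $\Theta\le CL^{-2p}$. Otherwise $\Theta L^{2p}\to\infty$, and the maximum is attained at an interior point $z_*$.

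Suppose first that $z_*$ stays bounded. Then $\lambda^2=o(\Theta)$, and $\varphi/\Theta$ converges to a nonzero solution of $(\Delta_S+n)\hat\varphi=0$ on $\R^n$ with $|\hat\varphi|\le\rho^p$. So $\hat\varphi\in\cZ$. Since $\hat\varphi(0)=0$ and $d\hat\varphi(0)=0$, this is impossible.

Suppose next that $|z_*|\to\infty$. Put $\theta=|\varphi(z_*)|\le\eta_0$, and compute at $z_*$ in the metric $e^{2w_0}\gamma$. The Schouten tensor of this metric is $\frac12I+O(\rho|x|^2)$, and $|x|^2=o(\theta)$. The eigenvalues of $-\nabla^2(\Theta\rho^p)$ are
\[
\tfrac p2\,\theta\rho\,\big[(-1-2p,1,\dots,1)+o(1)\big].
\]
The vector $(-1-2p,1,\dots,1)$ lies in $\Gamma_k$, because $2p<\tau$. The gradient terms are $O(\theta^2\rho)$, so they are absorbed if $\eta_0$ is small.

If $\varphi(z_*)>0$, comparison with $\Theta\rho^p$ gives $\frac n2e^{2\theta}\ge\frac n2+c\theta\rho$. If $\varphi(z_*)<0$, comparison with $-\Theta\rho^p$ and the inequality $f\le\sigma_1$ give $\frac n2e^{-2\theta}\le\frac n2-c\theta\rho$. Both are false for large $\rho$, and the claim follows.

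By (E), $|z|^2|\partial^2\varphi|\le C$ for $\frac12\le|z|\le2L$. Interpolation gives $|X_0\varphi|\le C(|z|/L)^p$ for $1\le|z|\le L$. From now on $X=X_0$. The quantities in \eqref{poh} then satisfy
\begin{equation}\label{eps}
|1-Z|+|S|\le\varepsilon(|z|),\qquad\varepsilon(t)=C\big(t^{-2}+(t/L)^p\big).
\end{equation}
Fix $t_0$ large and $\delta_2>0$ small so that $\varepsilon\le\frac1{10}$ on $[t_0,\delta_2L]$.

\medskip
\noindent{\bf Step 2. Monotonicity.} Define
\[
m(t)=\int_{\partial\Omega_t}T(X,\nu)\,d\sigma_g=\int_{\partial\Omega_t}|X|\,T(\nu,\nu)\,d\sigma_g\ \ge0 .
\]
We have $\dv(TX)=-(n-1)JZ-\langle B,S\rangle$. The coarea formula, \eqref{eps} and Lemma \ref{alg} give, on $[t_0,\delta_2L]$,
\[
-t\,m'(t)\ge(1-\varepsilon(t))(n-1)\int_{\partial\Omega_t}|X|\,J\,d\sigma_g\ge(1-\varepsilon(t))\,\beta\,m(t).
\]
The integral of $\varepsilon(t)\,dt/t$ over this interval is bounded. Hence, for $t_0\le t\le t'\le\delta_2L$,
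\begin{equation}\label{mono}
m(t')\le C\Big(\frac t{t'}\Big)^\beta m(t),\qquad\qquad\int_{t\le|z|\le\delta_2L}J\,dv_g\le Cm(t).
\end{equation}

\medskip
\noindent{\bf Step 3. An upper bound for the flux.} Let $t\to\infty$ with $t\le\min\{\delta_2L,\lambda^{-\sigma/n}\}$. We claim that $m(t)\le Ct^{-n}$. Put
\[
\omega^2=m(t)+\int_{\Omega_t}E\,dv_g+\sum_{2\le d<\sigma/2}\lambda^{2d}|H^{(d)}|^2 ,
\]
and suppose that $t^{-n}=o(\omega^2)$. Then $\lambda^\sigma=o(\omega^2)$. By \eqref{mono} and the convergence on compact sets, $\omega\to0$.

The sum involves only $d=2$ and $d=3$, and $2d+4<n$ for each of its terms. We may assume that $(\gamma-\delta)/\omega\to\hat H$ in $C^\infty_{loc}$, where $\hat H$ is a sum of polynomials \eqref{jets} of these degrees. Lemma \ref{low} applies to $\hat H$.

We first identify the limit of $\cA/\omega$. On compact sets $\cA\to0$ uniformly. Lemma \ref{alg} therefore gives $\int_{\Omega_r}|\cA|^2\le(n+o(1))\omega^2$ for each fixed $r$. We have $\dv\cA=dE$, and $|dE|\le C|\cA||\nabla\cA|$ by \eqref{exp}.

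The Cotton tensor $d^\nabla\cA$ of $g$ differs from that of $e^{2w_0}\gamma$ by a contraction of the Weyl tensor of $\gamma$ with $d\varphi$. Hence, locally uniformly,
\[
d^\nabla\cA=\omega\,d^\nabla b(\hat H)+o(\omega).
\]
For compactly supported symmetric tensors $\xi$ we have
\[
\int|\nabla\xi|^2\le C\int\big(|d^\nabla\xi|^2+|\dv\xi|^2+|\xi|^2\big).
\]
Applied to cutoffs of $\cA$, this shows that $\cA/\omega$ is bounded in $H^1_{loc}$. So $\cA/\omega$ converges in $L^2_{loc}$ to a trace-free tensor $\hat b\in L^2(\mathbb S^n)$.

The difference $\xi=\hat b-b(\hat H)$ is a trace-free Codazzi tensor on the punctured sphere, and it lies in $L^2$. It satisfies $\Delta_S\xi=n\xi$, so $\Delta_S|\xi|\ge n|\xi|$. By the mean value inequality $|\xi|=O(\mathrm{dist}^{-n/2})=o(\mathrm{dist}^{2-n})$ at the puncture, since $n\ge5$. The maximum principle gives $\xi=0$. Thus $\hat b=b(\hat H)$, and by \eqref{exp}
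\[
E/\omega^2\to\frac\kappa{n-1}|b(\hat H)|^2\qquad\text{in }L^1_{loc}.
\]

For $t_0\le|z|\le t$, Lemma \ref{alg} and \eqref{eps} give
\[
(n-1)EZ+\langle B,S\rangle\ge E-C|S|^2 .
\]
We also have $|S|\le C\omega|z|^{\sigma/2}$ there, so $\int_{r\le|z|\le t}|S|^2dv_g\le C\omega^2r^{\sigma-n}$ for $r\ge t_0$. Since $\int_{\partial\Omega_t}|X|=O(t^{-n})$, identity \eqref{poh} yields
\[
m(t)+\int_{\Omega_t\setminus\Omega_r}E+\int_{\Omega_r}\big[(n-1)EZ+\langle B,S\rangle\big]\le\big(Cr^{\sigma-n}+o(1)\big)\omega^2 .
\]
Divide by $\omega^2$, pass to the limit, and let $r\to\infty$. We obtain $Q_0(\hat H)\le0$, so $\hat H=0$ by Lemma \ref{low}.

Consequently the integrals over $\Omega_r$ and the sum in the definition of $\omega^2$ are $o(\omega^2)$. The last inequality then reads $1\le Cr^{\sigma-n}$, which is false for large $r$. This proves the claim.

\medskip
\noindent{\bf Step 4. The end of the neck.} Fix $0<\theta<\delta_2$. Apply Step 3 with $t=\min\{\theta L,\lambda^{-\sigma/n}\}$, and then \eqref{mono}. This gives
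\begin{equation}\label{flat}
L^{n-2}\int_{\theta L\le|z|\le\delta_2L}J\,dv_g\le C_\theta\,L^\tau t^{-n/k}\le C_\theta\big((\lambda L)^\tau+L^{-2}\big)\to0 .
\end{equation}

Put $v(y)=L^{n-2}e^{\frac{n-2}2w(Ly)}$. These functions are positive supersolutions of the conformal Laplacians of metrics which converge to $\delta$. They are locally bounded on $B_4\setminus\{0\}$. So they converge in $L^1_{loc}(\R^n\setminus\{0\})$ to a superharmonic function $\hat v\ge0$. On $B_1\setminus\{0\}$ they converge in $C^1_{loc}$, with local $C^2$ bounds.

By \eqref{flat} and $|A_g|\le J$, the metric $\hat v^{4/(n-2)}\delta$ has vanishing Schouten tensor on $B_{\delta_2}\setminus\{0\}$. So $\hat v^{-2/(n-2)}$ is a quadratic polynomial there. By Step 1 it is asymptotic to $|y|^2/2$ at the origin. Hence $\hat v=G:=(2/|y|^2)^{(n-2)/2}$ near the origin.

The function $\hat v-G$ is then superharmonic on $\R^n$, vanishes near the origin, and is bounded below by $-G$. By the minimum principle $\hat v=G$ on $\R^n\setminus\{0\}$. Test the equations for $v$ against a cutoff function, and use $J\ge\frac n2$. We get
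\[
\int_{2L\le|z|\le6L}e^{\frac{n+2}2w}dz\to0 .
\]
Since $w\le C$, the $g$-volume of this annulus tends to zero.

It follows that $Le^w$ is bounded on $\{3L\le|z|\le5L\}$. Otherwise the usual point selection gives a ball $B(z',e^{-w(z')})$ inside the larger annulus on which $w\le w(z')+\log2$. By (E) this ball has $g$-volume at least $c$, a contradiction.

Now (E) shows that $v\to G$ uniformly on $\{|y|=4\}$. This means that $\varphi\to0$ on $\partial\Omega_{4L}$, contrary to the choice of $L$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm2}.} If $\max u\cdot\min u$ is unbounded along a sequence of solutions, then $\max u\to\infty$. In the notation above, $\max u\le C\lambda^{-(n-2)/2}$. By Proposition \ref{neck}, $u\le C\lambda^{(n-2)/2}$ on a sphere $\{|x|=c\}$ of fixed radius. This is a contradiction.

If a solution exists, the conformal Laplacian of $g_0$ is positive, and its Green function is bounded below by a positive constant. Since $J\ge\frac n2$, we get $\min u\ge c\int_Mu^{\frac{n+2}{n-2}}dv_{g_0}$. Hence $\Vol(M,g)\le C\max u\cdot\min u\le C$. \qed

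\begin{rema}
For the metric \eqref{Sch} and its radial conformal Killing field, the flux of $T$ through the sphere of area radius $r$ is $(n-1)|\mathbb S^{n-1}|\,m\,r^\beta$. So the almost monotone quantity $t^\beta m(t)$ of Step 2 is a quasi-local form of the $k$-th root of the Gauss-Bonnet-Chern mass.
\end{rema}

\section{Problems}

The results above do not decide whether \eqref{sk} is solvable on every $k$-admissible manifold. They show that for $n\ge\max\{68,2k+8\}$ a proof cannot rest on an a priori bound for all solutions.

\

\noindent{\bf Problem 1.} {\it Does \eqref{sk} have a solution on every closed $k$-admissible manifold when $k\ge3$ and $n\ge2k+8$?}

\

The number $68$ comes from Lemma \ref{quartic} alone, and we do not claim that it is optimal. As in \cite{BM,DLW}, polynomials of higher degree should give lower dimensions, at the price of a larger value of $n-2k$.

\

\noindent{\bf Problem 2.} {\it For $n<68$, what are the exact ranges of $k$ in which compactness and the volume bound fail?}

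\

The perturbations $h_j$ in Section 5 are smooth but not analytic.

\

\noindent{\bf Problem 3.} {\it For $2\le k<n/2$, is the solution set of \eqref{sk} compact whenever $g_0$ is real analytic and not conformal to the round sphere?}

\begin{thebibliography}{99}

\bibitem{BG} T. Branson and A. R. Gover, Variational status of a class of fully nonlinear curvature prescription problems, Calc. Var. PDE 32 (2008), 253--262.

\bibitem{Br} S. Brendle, Blow-up phenomena for the Yamabe equation, J. Amer. Math. Soc. 21 (2008), 951--979.

\bibitem{BM} S. Brendle and F. C. Marques, Blow-up phenomena for the Yamabe equation II, J. Differential Geom. 81 (2009), 225--250.

\bibitem{BW} S. Brendle and Y. Wang, A dimension descent scheme for the positive mass theorem in arbitrary dimension, arXiv:2604.08473.

\bibitem{CGY} S.-Y. A. Chang, M. Gursky and P. Yang, An a priori estimate for a fully nonlinear equation on four-manifolds, J. Anal. Math. 87 (2002), 151--186.

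\bibitem{Ch} S.-Y. S. Chen, Local estimates for some fully nonlinear elliptic equations, Int. Math. Res. Not. (2005), 3403--3425.

\bibitem{DL} B. Deng and H. Lu, Green function asymptotics for the $\sigma_2$-Yamabe problem, arXiv:2608.17403.

\bibitem{DLW} B. Deng, H. Lu and J. Wei, Blow-up phenomena for the $\sigma_2$-Yamabe equation, arXiv:2607.11067.

\bibitem{GeW} Y. Ge and G. Wang, On a fully nonlinear Yamabe problem, Ann. Sci. \'Ecole Norm. Sup. 39 (2006), 569--598.

\bibitem{GWW} Y. Ge, G. Wang and J. Wu, A new mass for asymptotically flat manifolds, Adv. Math. 266 (2014), 84--119.

\bibitem{GL} L. Gong and Y. Y. Li, Conformal metrics of constant scalar curvature with unbounded volumes, preprint (2024).

\bibitem{GLM} L. Gong, Y. Y. Li and A. Matos, On the sharp vanishing order of the Weyl tensor at a blow-up point for the Yamabe equation in all dimensions, arXiv:2611.33646.

\bibitem{GVW} P. Guan, J. Viaclovsky and G. Wang, Some properties of the Schouten tensor and applications to conformal geometry, Trans. Amer. Math. Soc. 355 (2003), 925--933.

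\bibitem{GW1} P. Guan and G. Wang, Local estimates for a class of fully nonlinear equations arising from conformal geometry, Int. Math. Res. Not. (2003), 1413--1432.

\bibitem{GW2} P. Guan and G. Wang, A fully nonlinear conformal flow on locally conformally flat manifolds, J. Reine Angew. Math. 557 (2003), 219--238.

\bibitem{GV} M. Gursky and J. Viaclovsky, Prescribing symmetric functions of the eigenvalues of the Ricci tensor, Ann. of Math. 166 (2007), 475--531.

\bibitem{KMS} M. Khuri, F. C. Marques and R. Schoen, A compactness theorem for the Yamabe problem, J. Differential Geom. 81 (2009), 143--196.

\bibitem{LP} J. Lee and T. Parker, The Yamabe problem, Bull. Amer. Math. Soc. 17 (1987), 37--91.

\bibitem{LL} A. Li and Y. Y. Li, On some conformally invariant fully nonlinear equations, II. Liouville, Harnack and Yamabe, Acta Math. 195 (2005), 117--154.

\bibitem{LN1} Y. Y. Li and L. Nguyen, A compactness theorem for a fully nonlinear Yamabe problem under a lower Ricci curvature bound, J. Funct. Anal. 266 (2014), 3741--3771.

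\bibitem{LN2} Y. Y. Li and L. Nguyen, Harnack inequalities and B\^ocher-type theorems for conformally invariant, fully nonlinear degenerate elliptic equations, Comm. Pure Appl. Math. 67 (2014), 1843--1876.

\bibitem{LN3} Y. Y. Li and L. Nguyen, A generalized mass involving higher order symmetric functions of the curvature tensor, Ann. Henri Poincar\'e 14 (2013), 1733--1746.

\bibitem{LN4} Y. Y. Li and L. Nguyen, Existence and uniqueness of Green's functions to nonlinear Yamabe problems, Comm. Pure Appl. Math. 76 (2023).

\bibitem{LZ} Y. Y. Li and L. Zhang, Compactness of solutions to the Yamabe problem II, Calc. Var. PDE 24 (2005), 185--237.

\bibitem{Ma1} F. C. Marques, A priori estimates for the Yamabe problem in the non-locally conformally flat case, J. Differential Geom. 71 (2005), 315--346.

\bibitem{Ma2} F. C. Marques, Blow-up examples for the Yamabe problem, Calc. Var. PDE 36 (2009), 377--397.

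\bibitem{Sa} O. Savin, Small perturbation solutions for elliptic equations, Comm. Partial Differential Equations 32 (2007), 557--578.

\bibitem{Sc} R. Schoen, On the number of constant scalar curvature metrics in a conformal class, in: Differential Geometry, Pitman Monogr. Surveys Pure Appl. Math. 52 (1991), 311--320.

\bibitem{STW} W. Sheng, N. Trudinger and X.-J. Wang, The Yamabe problem for higher order curvatures, J. Differential Geom. 77 (2007), 515--553.

\bibitem{Vi} J. Viaclovsky, Conformal geometry, contact geometry, and the calculus of variations, Duke Math. J. 101 (2000), 283--316.

\end{thebibliography}

\end{document}
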